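\documentclass[11pt,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{problem}{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\Om}{\Omega}
\newcommand{\hh}{\mathfrak h}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
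\newcommand{\proofstep}[2]{\textbf{Step #1. #2.}\enspace}

\begin{document}

\title[Continuous boundaries and finite-volume quotients]
{Continuous Boundaries and Finite-Volume Quotients of Uniformly
Squeezing Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Om\subset\C^n$ be a bounded domain whose squeezing function is
bounded away from zero, and suppose that $\Om$ has a quotient of
finite K\"ahler--Einstein volume. We show that $\Om$ is biholomorphic
to a bounded symmetric domain if its boundary is locally the graph of
a continuous function, or if it is starlike. This extends the theorem
of Kuai, Liu and Wu on convex domains. Conjugating inward translations
by automorphisms produces a holomorphic vector field that does not
increase volume. The main step converts any such field into a complete
one by rescaling at points that stay out of the cusps. If this were
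impossible, a selection of base points would give a limit with a
half-plane semigroup and a nondiscrete limit group, for which the
logarithmic orbit multiplicity has a subharmonic minorant. A
holomorphic tensor built from the Lie algebra of the limit group shows
that no such minorant exists.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

A bounded pseudoconvex domain $\Om\subset\C^n$ carries a unique
complete K\"ahler--Einstein metric of Ricci curvature $-1$
\cite{CY,MY}. It has a \emph{finite-volume quotient} if
$\Gamma\backslash\Om$ has finite volume in this metric for some
discrete subgroup $\Gamma<\Aut(\Om)$; torsion is allowed. Bounded
symmetric domains have such quotients. So do many nonsymmetric domains,
among them Teichm\"uller spaces and the universal covers constructed by
Griffiths \cite{Gri}.

Frankel \cite{Fra89} proved that a bounded convex domain with a compact
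quotient is symmetric. The finite-volume version was a folklore
conjecture until its recent proof by Kuai, Liu and Wu
\cite[Theorem~1]{KLW}. Both arguments depend on convex geometry.

A bounded convex domain has two properties that are far weaker than
convexity. It has \emph{continuous boundary}: near each boundary point,
in suitable real orthogonal coordinates, it is the region above the
graph of a continuous function. It is also \emph{uniformly squeezing}
\cite{Fra91,KZ}: for some $a>0$ and every $x\in\Om$ there is a
holomorphic embedding
\begin{equation}\label{eq:squeezing}
 f_x:\Om\hookrightarrow\BB^n,\qquad f_x(x)=0,\qquad
 a\BB^n\subset f_x(\Om).
\end{equation}
Teichm\"uller spaces share the second property. This suggests the
following nonconvex form of the conjecture.

\begin{problem}
Let $\Om$ be a uniformly squeezing bounded domain with a finite-volume
quotient. Does a Lipschitz boundary, or even a continuous one, force
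$\Om$ to be symmetric?
\end{problem}

We prove that it does, and that the same is true of starlikeness.

\begin{thm}\label{thm:main}
Let $\Om\Subset\C^n$ be a uniformly squeezing domain with a
finite-volume quotient. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\Om$ is biholomorphic to a bounded symmetric domain.
\item $\Om$ is biholomorphic to a bounded domain with continuous
boundary.
\item $\Om$ is biholomorphic to a starlike domain in $\C^n$.
\item The identity of $\Om$ can be joined to a constant map by a
continuous path of holomorphic self-maps.
\end{enumerate}
\end{thm}

The quotient is not assumed to be quasi-projective or of finite
topological type. The theorem rests on an intrinsic statement that does
not mention the boundary. Call a holomorphic vector field
\emph{volume-contracting} if its local flow does not increase the
K\"ahler--Einstein volume form in positive time. By the Schwarz lemma,
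generators of holomorphic semigroups have this property. A field is
\emph{complete} if its flow exists for all real times.

\begin{thm}\label{thm:fields}
Let $\Om\Subset\C^n$ be uniformly squeezing, and let $\Gamma<\Aut(\Om)$
be discrete with $\Gamma\backslash\Om$ of finite volume. For every
nonzero volume-contracting field $X$ on $\Om$ there are
$\gamma_j\in\Gamma$ and $c_j\in\C$ such that $c_j\gamma_j^*X$ converges
locally uniformly to a nonzero complete holomorphic vector field.
\end{thm}

In particular, if $\Aut(\Om)$ is discrete, then the identity is isolated
among all holomorphic self-maps of $\Om$
(Corollary~\ref{cor:discrete}). Uniform squeezing is used throughout
the proof, and we do not know whether it can be omitted.

\subsection{Related results}

The closest earlier work is that of Kuai, Liu and Wu \cite{KLW}.
Theorem~\ref{thm:main} contains their theorem on convex domains. We use
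their splitting theorem, recalled as Theorem~\ref{thm:split} below.
Their complete vector field comes from a special extreme point of a
convex body and from its supporting hyperplanes.
Theorem~\ref{thm:fields} replaces that construction.

For compact quotients, uniform squeezing is automatic. There the ball
is characterized by a $C^2$ boundary (Wong \cite{Won} and Rosay
\cite{Ros}), and by a $C^{1,1}$ boundary (Zimmer \cite{Zcpt}).
Semialgebraic bounded domains with compact quotient are shown to be
symmetric in \cite{OAI}. In finite volume, Zimmer \cite{Zfin}
characterized the ball among pseudoconvex domains with $C^2$ boundary,
and Pu and Wang \cite{PW} showed that a piecewise $C^2$ boundary forces
a product of balls. These two results do not assume uniform squeezing
and are not contained in Theorem~\ref{thm:main}. They require two
derivatives of the boundary, whereas we require none.

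Markovic \cite{Mar} proved that the Teichm\"uller space of a closed
surface of genus at least two has no bounded convex realization. Local
convexity of bounded realizations is studied in \cite{LPW} and excluded
in \cite{Loc}. Those results concern Teichm\"uller spaces only, but the
last one applies at every individual boundary point, which ours does not.

Our starting point is Qin's paper on normal limits of the squeezing
function \cite{Qin}, from which we take two ideas. The first is to
conjugate inward translations by charts, so that the limit is a
semigroup with time in a half-plane and with automorphisms at imaginary
times \cite[Proposition~4.4]{Qin}. The second is to choose the scales by
a contact argument, so that a one-sided bound survives in the limit
\cite[Lemma~2.4]{Qin}. In \cite{Qin} the limit is the ball. Here it is
unknown, and base points are selected with respect to a discrete group.

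Producing one-parameter groups by rescaling goes back to Frankel
\cite{Fra89}, and Choi and Lee \cite{CL} obtain complete fields by
rescaling K\"ahler--Einstein potentials. The principle that short group
elements become longer on average is due to Kazhdan and Margulis
\cite{KM}; Eskin and Margulis \cite{EM} use it to prove recurrence on
homogeneous spaces. Section~\ref{sec:thin} proves an analogue in which
no ambient Lie group is available.

\subsection{Proof strategy and organization}

Minus the divergence of a holomorphic field $X$ is an eigenfunction
$h_X$ of the Laplacian. A nonzero multiple of $X$ is complete when $h_X$
has constant argument. If $X$ is volume-contracting, then
$\Rea h_X\ge0$, and Harnack's inequality makes the argument almost
constant near points where it is almost extremal. For a compact quotient
this already gives Theorem~\ref{thm:fields}. In finite volume, all such
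points might escape into the cusps.

We therefore penalize the extremal problem by a function $\theta$, the
logarithm of the number of nearby orbit points. If the selected points
still escape, the limit group is nondiscrete, and $\theta$ has a
minorant that is subharmonic for a drift Laplacian attached to the limit
semigroup. On the other hand, the covolume of the Lie algebra of the
limit group dominates a holomorphic tensor. The Carath\'eodory norm of
that tensor gives a strict subsolution. Comparing the two functions on a
limit whose group has maximal dimension yields a contradiction.

Section~\ref{sec:prelim} contains the facts on vector fields and pointed
limits. Section~\ref{sec:groups} constructs the tensor, and
Section~\ref{sec:thin} proves Theorem~\ref{thm:fields}. The boundary
enters only in Section~\ref{sec:main}, where Theorem~\ref{thm:main} is
proved. Section~\ref{sec:applications} gives applications and examples.

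\section{Preliminaries}\label{sec:prelim}

We fix notation and prove two lemmas on holomorphic vector fields. We
then define pointed limits and describe how their base points are chosen.

\subsection{Notation and conventions}

Write $\BB^n$ for the unit ball, $\DD=\BB^1$, and
$\HH=\{s\in\C:\Rea s>0\}$. Spaces of maps carry the compact-open
topology. Constants $c,C>0$ may change from line to line.

\textbf{The metric.}
For a bounded pseudoconvex open set $D\subset\C^n$, let $\varphi_D$ be
the potential with
\[
 g_{j\bar k}=\partial_j\partial_{\bar k}\varphi_D,\qquad
 \det(g_{j\bar k})=e^{\varphi_D},
\]
where $g$ is complete on each component. Put
$\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$. Unless they are called
Euclidean, norms, distances and balls $B(x,r)$ refer to $g$. For a
holomorphic map $F:D\to D'$ between two such sets, the Schwarz lemma for
volume forms \cite{Yau,MY} states that
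\begin{equation}\label{eq:schwarz}
 \varphi_{D'}\circ F+\log|\det dF|^2\le\varphi_D.
\end{equation}
By Yeung \cite[Theorems~1 and~2]{Yeu}, a uniformly squeezing domain is
pseudoconvex, its metric $g$ is uniformly equivalent to its Kobayashi
and Carath\'eodory metrics, and $g$ has \emph{bounded geometry}: the
injectivity radius is bounded below, and each covariant derivative of
the curvature is bounded. The letter $N$ always denotes a uniformly
squeezing domain. A continuous function $\sigma$ on $N$ is
\emph{coarsely Lipschitz} if
$|\sigma(x)-\sigma(y)|\le C(1+\dist(x,y))$.

\textbf{Eigenfunctions.}
By an \emph{eigenfunction} we mean a solution of $\Delta u=u$. A
nonnegative eigenfunction is positive or identically zero. By Harnack's
inequality and elliptic estimates it satisfies
\begin{equation}\label{eq:harnack}
 |\nabla^lu|\le C_lu\qquad(l\ge1).
\end{equation}
For a positive eigenfunction $u$, set
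\[
 L_uf=u^{-1}(\Delta-1)(uf)
     =\Delta f+u^{-1}g^{j\bar k}(u_{\bar k}f_j+u_jf_{\bar k}).
\]
The quotient of any eigenfunction by $u$ is $L_u$-harmonic. An
\emph{$L_u$-subharmonic} function is a locally integrable $w$ with
$L_uw\ge0$ in the sense of distributions. We use its upper
semicontinuous representative satisfying the submean inequality.

\subsection{Divergence and complete vector fields}

For a holomorphic field $X=\sum X^j\partial_j$ on $N$, let $\Phi_s$ be
its local flow. Differentiation along the flow in real time is
$X+\overline X$. Put
\[
 h_X=-\sum\partial_jX^j-X\varphi_N,\qquad
 \norm X=\bigl(|X|^2+|\nabla X|^2\bigr)^{1/2}.
\]
Both are functions on $N$, and $|h_X|\le C\norm X$. The Lie derivative of
the volume form $dV$ along the flow is $-2\Rea h_X\,dV$. Thus $X$ is
volume-contracting exactly when $\Rea h_X\ge0$. Differentiation gives
Matsushima's identities \cite{Mat}
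\begin{equation}\label{eq:matsushima}
 \partial_{\bar k}h_X=-g_{j\bar k}X^j,\qquad \Delta h_X=h_X.
\end{equation}
In particular, $h_X$ determines $X$.

\begin{lem}\label{lem:fields}
Let $X\ne0$ be a holomorphic field on $N$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $X$ is complete if and only if $\Rea h_X=0$. In that case it is a
Killing field.
\item If $\Rea h_X\ge0$, then $\log\norm X$ is Lipschitz, with a constant
depending only on the bounds for the geometry.
\item If $u=h_X$ is real and positive, then $\Phi_s$ maps $N$ into $N$
for all $s\in\overline\HH$, the maps $\Phi_{it}$, $t\in\R$, are
automorphisms, and
\begin{equation}\label{eq:drift}
 L_u=\Delta-u^{-1}(X+\overline X).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Write $u=\Rea h_X$ and $\xi=X+\overline X$. The Einstein equation gives
$(\mathcal L_\xi g)_{j\bar k}=-2u_{j\bar k}$. Automorphisms are
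isometries, and Killing fields of a complete metric are complete. This
proves (i).

For any vector field, $\nabla^2\xi$ is a linear combination of
$\nabla\mathcal L_\xi g$ and the curvature applied to $\xi$. If $u\ge0$,
then \eqref{eq:harnack} gives $|\nabla^2X|\le C(|X|+u)\le C\norm X$.
Integration along geodesics proves (ii).

In (iii), $iX$ is complete by (i). By \eqref{eq:matsushima},
$\xi u=-2|X|^2\le0$ and $|X|=|\bar\partial u|\le Cu$. Forward
trajectories therefore have bounded speed and exist for all time. The
flows of $X$ and $iX$ commute, which gives the semigroup. Formula
\eqref{eq:drift} follows from \eqref{eq:matsushima}.
\end{proof}

We call a field as in (iii) a \emph{half-plane generator}.

The next lemma uses two known results. First, let $Z$ be a holomorphic
field on a Stein manifold such that $iZ$ is complete, and let
$b(x)\in(0,\infty]$ be the forward lifetime of $x$ under $Z$. Then $-b$
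is plurisubharmonic or identically $-\infty$ (Forstneri\v c \cite{For}).
Second, if $\mathcal D\subset\C\times\C^n$ is bounded and pseudoconvex,
with slices $D_s$, then $(s,x)\mapsto\varphi_{D_s}(x)$ is
plurisubharmonic on $\mathcal D$ (Choi \cite{Cho}; see also Tsuji
\cite{Tsu}, who derives it from Berndtsson's theorem \cite{Ber} on
Bergman kernels).

\begin{lem}[A positive majorant]\label{lem:majorant}
For every complete holomorphic field $Y\ne0$ on $N$ there is a positive
eigenfunction $U$ with $|h_Y|\le U\le C\norm Y$.
\end{lem}

\begin{proof}
We shrink the domain along the flow and differentiate the potential. Let
$Z=iY$, so that $h_Z$ is real. Let $\Phi$ be its flow and $b$ its forward
lifetime. Put $N_r=\{b>r\}$ and $\varphi_r=\varphi_{N_r}$; thus $N_r=N$
for $r\le0$. The set $\{(s,x):\Rea s<b(x)\}$ is pseudoconvex. Applying
the second result to its bounded truncations shows that
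$r\mapsto\varphi_r(x)$ is convex for $r<b(x)$. It is nondecreasing by
\eqref{eq:schwarz}.

By Lemma~\ref{lem:fields}(ii), $N_r$ contains $B(x,1)$ when
$r=c/\norm Y(x)$. This ball contains a holomorphic coordinate ball of
uniform size, so $\varphi_r(x)\le\varphi_0(x)+C$ by \eqref{eq:schwarz}.
Convexity now gives
\begin{equation}\label{eq:quotient}
 0\le\frac{\varphi_r(x)-\varphi_0(x)}r\le C\norm Y(x)
 \qquad\bigl(0<r\le c/\norm Y(x)\bigr),
\end{equation}
and the quotient decreases to a limit $U_+(x)$ as $r\downarrow0$.

Yau's Schwarz lemma \cite{Yau}, applied to the inclusion of $N_r$ in a
large ball, bounds the metrics of $N_r$ below by a fixed Euclidean
metric. Their determinants are locally bounded above by
\eqref{eq:quotient}. The Evans--Krylov and Schauder estimates then give
$\varphi_r\to\varphi_0$ in $C^\infty_{\mathrm{loc}}$. Subtract the two
Monge--Amp\`ere equations and divide by $r$. The quotient in
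\eqref{eq:quotient} solves a linear elliptic equation whose operator
converges smoothly to $\Delta-1$. Hence $\Delta U_+=U_+$.

Since $\Phi_r$ maps $N_r$ into $N$, \eqref{eq:schwarz} gives
$\varphi_r\ge\varphi_0-2rh_Z+O(r^2)$ at each point. Thus $U_+\ge-2h_Z$.
The same construction for $-Z$ gives $U_-\ge2h_Z$. Both functions are
nonnegative, and $U=U_++U_-$ has the stated properties.
\end{proof}

\subsection{Pointed limits and orbit multiplicity}\label{subsec:limits}

Let $P\to N$ be the unitary frame bundle, with the metric defined by the
Levi-Civita connection. It has bounded geometry, and $\Aut(N)$ acts on it
freely, properly and isometrically. We normalize the fiber metric so that
the lift of a Killing field $Y$ has length $\norm Y(x)$ at each frame
over $x$.

For a closed subgroup $H<\Aut(N)$ with left Haar measure $\mu$, define
\[
 \theta(x)=\log\int_H\max\{2-\dist(x,ax),0\}\,d\mu(a).
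\]
Fix a frame $e$ over $x$ and regard $\mu$ as an invariant measure on the
orbit $He$. Balls of equal radius centered on the orbit have equal
measure. Volume comparison therefore gives
\begin{equation}\label{eq:packing}
 \mu\bigl(He\cap B(e,R)\bigr)
 \le C_\varepsilon e^{CR}\mu\bigl(He\cap B(e,\varepsilon)\bigr)
 \qquad(R,\varepsilon>0).
\end{equation}
Since $\dist(x,ax)\le\dist(y,ay)+2\dist(x,y)$, the function $\theta$ is
coarsely Lipschitz. For a discrete group we use counting measure, so that
$\theta\ge0$.

Let $x_j\in N$. By bounded geometry, a subsequence of the pointed
K\"ahler manifolds $(N,x_j)$ converges smoothly to a complete
K\"ahler--Einstein manifold $(N',x')$. The embeddings
\eqref{eq:squeezing}, and their inverses on $a\BB^n$, are locally
uniformly Lipschitz by the comparison with the Kobayashi metric. They
subconverge, and Hurwitz's theorem shows that $N'$ is biholomorphic to a
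uniformly squeezing domain with the same constant.

Choose frames $e_j$ over $x_j$ converging to $e'$. Along a further
subsequence, the orbits $He_j$ converge to the orbit $H'e'$ of a closed
subgroup $H'<\Aut(N')$, whose elements are the limits of elements of $H$;
see \cite{FY}. By \eqref{eq:packing}, the measures $e^{-\theta(x_j)}\mu$
subconverge to an invariant measure on $H'e'$, that is, to a Haar
measure. Consequently
\begin{equation}\label{eq:theta-limit}
 \theta-\theta(x_j)\longrightarrow\theta'
 \qquad\text{locally uniformly}.
\end{equation}
We call $(N',H')$ a \emph{limit of $(N,H)$ along $x_j$}, and pass to
subsequences without further comment. A limit of a limit is again a
limit, by a diagonal argument.

Other objects can be carried along. If $u$ is a positive eigenfunction,
then $u/u(x_j)$ converges smoothly to a positive eigenfunction $u'$, by
\eqref{eq:harnack}. If $X$ is a half-plane generator, then $X/h_X(x_j)$
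converges to one, by \eqref{eq:matsushima}. Finally, let $w_j$ be
$L_u$-subharmonic, with $w_j(x_j)=0$, and suppose that they are uniformly
bounded above on $B(x_j,R)$ for each $R$. The submean inequality gives
local $L^1$ bounds, so $w_j$ subconverges in $L^1_{\mathrm{loc}}$ to an
$L_{u'}$-subharmonic function.

\subsection{Selecting base points}

The following lemma takes the place of the scale selection in \cite{Qin}.
It is a form of Ekeland's variational principle \cite{Eke}.

\begin{lem}\label{lem:selection}
Let $\sigma$ be coarsely Lipschitz on $N$, and let
$\beta_j:N\to[0,\infty]$ be lower semicontinuous. Suppose that
$\sigma(y_j)\to\infty$ and $\beta_j(y_j)\le2j^{-2}\sigma(y_j)$. Then there
are $x_j\in N$ with $\sigma(x_j)\to\infty$, $\beta_j(x_j)<\infty$, and
\[
 \beta_j\ge\beta_j(x_j)-j^{-1}\dist(\cdot,x_j)\qquad\text{on }N.
\]
\end{lem}

\begin{proof}
Let $x_j$ minimize $\beta_j+j^{-1}\dist(\cdot,y_j)$. The displayed bound
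follows from the triangle inequality. Comparison with the value at $y_j$
gives $\dist(x_j,y_j)\le2\sigma(y_j)/j$. Hence
$\sigma(x_j)\ge(1-2C/j)\sigma(y_j)-C\to\infty$.
\end{proof}

\section{Limit groups and holomorphic tensors}\label{sec:groups}

In this section and the next, $\Om$ is uniformly squeezing and
$\Gamma<\Aut(\Om)$ is discrete. Finite volume is assumed only where
stated. A \emph{limit pair} is a limit $(N,H)$ of $(\Om,\Gamma)$; this
includes $(\Om,\Gamma)$ itself.

Let $\hh$ be the Lie algebra of $H$, viewed as a real algebra of complete
holomorphic fields, and fix a basis $Y_1,\ldots,Y_k$. Let $v(x)$ be the
volume of the parallelepiped it spans for the Euclidean norm
$Y\mapsto\norm Y(x)$ on $\hh$. Put $v=1$ if $k=0$. By
Lemma~\ref{lem:fields}(ii), $\log v$ is Lipschitz.

\subsection{Nilpotency and jumps in dimension}

\begin{lem}\label{lem:nilpotent}
The Lie algebra $\hh$ of a limit pair is nilpotent.
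\end{lem}

\begin{proof}
Let $P$ be the frame bundle of $\Om$. Apply the Margulis lemma of
Kapovitch and Wilking \cite[Theorem~1]{KW} to the complete manifold
$\Gamma\backslash P$, which has bounded curvature. It gives
$\varepsilon>0$ and an integer $C$ with the following property. For each
frame $e$, the group generated by
$\{\gamma\in\Gamma:\dist(e,\gamma e)<\varepsilon\}$ has a nilpotent
subgroup of index at most $C$ and step at most $\dim P$. That subgroup
contains all $C!$-th powers.

Elements of $H$ near the identity are limits of such $\gamma$. Thus all
commutators of length $\dim P+1$ in their $C!$-th powers are trivial.
These powers fill a neighborhood of the identity in $H$.
\end{proof}

The identity component of $H$ contributes about $1/v$ to the multiplicity
$e^\theta$. The remaining part is measured by the coarsely Lipschitz
function
\begin{equation}\label{eq:sigma}
 \sigma=\theta+\log v.
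\end{equation}

\begin{lem}\label{lem:jump}
Let $(N',H')$ be a limit of a limit pair $(N,H)$ along $x_j$. Then
$\dim H'\ge\dim H$. The inequality is strict if $\sigma(x_j)\to\infty$.
\end{lem}

\begin{proof}
Bases of $\hh$ that are orthonormal at $x_j$ converge, by
Lemma~\ref{lem:fields}(ii), to an orthonormal basis of a $k$-dimensional
subalgebra $\hh_\infty$ of the Lie algebra of $H'$. This proves the first
assertion.

Fix a small $r>0$. The sets
$\Sigma_j=\{\exp(Y)e_j:Y\in\hh,\ \norm Y(x_j)\le r\}$ are embedded
$k$-discs that converge smoothly, so their volumes are bounded. On
$He_j$, Riemannian $k$-volume equals a fixed multiple of $v(x_j)\mu$.
Suppose $\sigma(x_j)\to\infty$. By \eqref{eq:packing}, the $k$-volume of
$He_j\cap B(e_j,\varepsilon)$ tends to infinity for every
$\varepsilon>0$. Hence there are $a_j\in H$ with $a_je_j\notin\Sigma_j$
and $\dist(e_j,a_je_j)\to0$.

A point $\exp(Z_j)e_j$ of $\Sigma_j$ nearest to $a_je_j$ is an interior
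point of the disc. Put $b_j=\exp(-Z_j)a_j$. The shortest segment from
$e_j$ to $b_je_j$ is orthogonal to $\Sigma_j$, and its length
$\varepsilon_j$ is positive and tends to zero. An isometry is determined
by the image of one frame through the exponential map. Thus the
displacements of $b_j$, divided by $\varepsilon_j$, converge to a Killing
field, and $b_j^{\lfloor t/\varepsilon_j\rfloor}$ converges to its flow.
This flow lies in $H'$. Its generator has norm one at $e'$ and is
orthogonal there to $\hh_\infty$. Therefore $\dim H'>k$.
\end{proof}

\subsection{A tensor dominated by the covolume}

The field $Y_1\wedge\cdots\wedge Y_k$ has norm at most $Cv$, but it
vanishes identically when the orbits have complex tangents. This happens
for the Heisenberg group acting on the ball. We compensate by inserting
Lie brackets.

\begin{prop}\label{prop:tensor}
Let $(N,H)$ be a limit pair with $k\ge1$. For some $q\ge1$ there is a
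nonzero holomorphic section $T$ of $(T^{1,0}N)^{\otimes q}$ that is a sum
of tensor products of elements of $\hh$ and satisfies $|T|\le Cv$.
\end{prop}

\begin{proof}
For $0\le2m\le k$, put
\[
 T^{(m)}=\sum_{\pi\in S_k}\operatorname{sgn}(\pi)\,
 [Y_{\pi(1)},Y_{\pi(2)}]\otimes\cdots\otimes
 [Y_{\pi(2m-1)},Y_{\pi(2m)}]\otimes
 Y_{\pi(2m+1)}\otimes\cdots\otimes Y_{\pi(k)}.
\]
This tensor has $q=k-m\ge1$ factors. It is alternating and multilinear in
the basis. Passing to a basis that is orthonormal at $x$ gives
$|T^{(m)}(x)|\le Cv(x)$. It remains to find $m$ with $T^{(m)}\ne0$.

\proofstep{1}{Isotropy at a generic point}
Choose $x$ near which both evaluation maps, the real-linear one on $\hh$
and the complex-linear one on $\hh\otimes\C$, have constant rank. Let $E$
be the image bundle of either map, and suppose that $Y$ lies in its
kernel at $x$. Since $Y$ is a section of $E$, its linear part $dY_x$
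takes values in $E_x$. On $E_x$ it is induced by $-\ad Y$. By
Lemma~\ref{lem:nilpotent}, $dY_x$ is nilpotent.

In the real case $dY_x$ is also skew-Hermitian. It is therefore zero, and
$Y=0$. So evaluation at $x$ is injective on $\hh$. In the complex case,
$h_Y(x)=-\operatorname{tr}dY_x=0$. So there is a complex covector
$\alpha$ at $x$ with $\alpha(Y(x))=h_Y(x)$ for all $Y\in\hh$.

\proofstep{2}{Contraction with $\alpha$}
For $Y,Y'\in\hh$, the function $h_{Y'}$ is purely imaginary, and
\eqref{eq:matsushima} gives $Yh_{Y'}=\ip Y{Y'}$. Hence, at $x$,
\[
 \alpha([Y,Y'])=h_{[Y,Y']}=Yh_{Y'}-Y'h_Y=2i\Ima\ip Y{Y'}.
\]
Let $2m$ be the rank of the skew form $\Ima\ip Y{Y'}(x)$ on $\hh$. A
change of basis only multiplies $T^{(m)}$ by a nonzero constant, so we may
assume that $Y_{2m+1},\ldots,Y_k$ span the kernel of this form. Their
Hermitian Gram matrix at $x$ is real, and it is positive definite by
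Step~1. Their values at $x$ are therefore independent over $\C$.

Contract the first $m$ factors of $T^{(m)}(x)$ with $\alpha$. The result
is $Y_{2m+1}(x)\wedge\cdots\wedge Y_k(x)$ times a nonzero multiple of the
Pfaffian of the form on $Y_1,\ldots,Y_{2m}$, with empty products equal to
one. Thus $T^{(m)}(x)\ne0$.
\end{proof}

\section{Half-plane semigroups and the thin part}\label{sec:thin}

We first turn the tensor into a strict subsolution for the drift
Laplacian of a half-plane generator. This excludes subharmonic minorants
of $\theta$ on nondiscrete limits. We then show that such a minorant
would exist if Theorem~\ref{thm:fields} failed.

\subsection{A strict subsolution}

\begin{prop}\label{prop:subsolution}
Let $(N,H)$ be a limit pair with $\dim H\ge1$. Let $X$ be a half-plane
generator on $N$, and put $u=h_X$. There are $c>0$ and an
$L_u$-subharmonic function $\ell$ such that
\[
 \ell\le\log v,\qquad L_u\ell\ge c.
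\]
\end{prop}

No relation between $X$ and $H$ is assumed.

\begin{proof}
\proofstep{1}{The Carath\'eodory norm of the tensor}
Take $T$ from Proposition~\ref{prop:tensor}. For
$\tau\in(T_x^{1,0}N)^{\otimes q}$, define
\[
 |\tau|_*=\sup_{f_1,\ldots,f_q\in\mathcal O(N,\DD)}
 \frac{|(df_1\otimes\cdots\otimes df_q)(\tau)|}
      {\prod_l(1-|f_l(x)|^2)}.
\]
This is a continuous norm that is not increased by holomorphic self-maps.
It is uniformly equivalent to $|\tau|$, by the comparison of $g$ with the
Carath\'eodory metric. Put $\ell_0=\log|T|_*$.

If $T(x)\ne0$, Montel's theorem gives extremal functions $f_l$ with
$f_l(x)=0$. They satisfy $\prod|df_l(x)|\ge c$. The function
\[
 \log|(df_1\otimes\cdots\otimes df_q)(T)|-\sum_l\log(1-|f_l|^2)
\]
touches $\ell_0$ from below at $x$, and its Laplacian there is
$\sum|df_l(x)|^2\ge c$. Thus $\ell_0$ is a viscosity subsolution, and
hence a distributional one:
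\begin{equation}\label{eq:laplace}
 \Delta\ell_0\ge c\qquad\text{on }N.
\end{equation}

\proofstep{2}{The derivative along the semigroup}
The field $iX$ belongs to the Lie algebra of $\Aut(N)$. Hence the Lie
derivative $\mathcal L_X$ preserves the finite-dimensional complex span
of the $q$-fold tensor products of elements of that algebra. So
$T_s=e^{s\mathcal L_X}T$ is entire in $s$, and
\[
 (\Phi_s)_*\bigl(T_s(x)\bigr)=T(\Phi_s(x))\qquad(s\in\overline\HH).
\]
For $T(x)\ne0$, put $\psi_x(s)=\log|T_s(x)|_*$. This function is
subharmonic on $\C$. Self-maps do not increase the norm, and
automorphisms preserve it. Therefore
\begin{equation}\label{eq:psi}
 \ell_0(\Phi_r(x))\le\psi_x(r)\quad(r\ge0),\qquad
 \psi_{\Phi_{it}(x)}(s)=\psi_x(s+it)\quad(t\in\R).
\end{equation}

All scalar components of $T_s(x)$, for all $x$, solve one linear ordinary
differential equation with constant coefficients. Norms on its solution
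space are equivalent, so
\[
 \max_{|s|\le4}\psi_x\le\max_{|s|\le1}\psi_x+C,
\]
with $C$ independent of $x$. Consequently the Riesz decomposition of
$\psi_x$ on $|s|<3$ has mass at most $C$, and its harmonic part has
gradient at most $C$ on $|s|\le2$. For every $\zeta\in\C$,
\[
 \int_\R\bigl|\log|r+it-\zeta|-\log|it-\zeta|\bigr|\,dt
 =\pi\bigl||r-\Rea\zeta|-|\Rea\zeta|\bigr|\le\pi r.
\]
Set $E_r(x)=r^{-1}|\psi_x(r)-\psi_x(0)|$ for $0<r\le1$. The preceding
bounds and \eqref{eq:psi} give, almost everywhere,
\[
 \frac{\ell_0\circ\Phi_r-\ell_0}r\le E_r,\qquad
 \int_0^1E_r\circ\Phi_{it}\,dt\le C.
\]
The maps $\Phi_{it}$ preserve volume, so the measures $E_r\,dV$ have
locally bounded mass. A weak limit as $r\downarrow0$ is a measure $E\ge0$
with
\begin{equation}\label{eq:error}
 (X+\overline X)\ell_0\le E,\qquad
 \int_0^1\Phi_{it}^*E\,dt\le C\,dV.
\end{equation}

\proofstep{3}{Removing the error}
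Let $G$ be the minimal positive Green operator of $1-\Delta$. It commutes
with isometries and satisfies $G1\le1$. By \eqref{eq:error},
$\int_0^1(GE)\circ\Phi_{it}\,dt\le C$. Hence $GE$ is locally integrable,
and $(1-\Delta)GE=E$. Put
\[
 \ell=\ell_0-u^{-1}GE-C'.
\]
For large $C'$ we have $\ell\le\log v$. By \eqref{eq:drift},
\eqref{eq:laplace} and \eqref{eq:error},
\[
 L_u\ell=\Delta\ell_0-u^{-1}(X+\overline X)\ell_0+u^{-1}E\ge c.\qedhere
\]
\end{proof}

\subsection{Exclusion of subharmonic minorants}

\begin{thm}\label{thm:minorant}
Let $(N,H)$ be a limit pair, let $X$ be a half-plane generator on $N$,
and put $u=h_X$. If $\theta$ has an $L_u$-subharmonic minorant, then $H$
is discrete.
\end{thm}

\begin{proof}
Suppose not. The dimensions of the limit groups are at most $n^2+2n$, so
we may choose a counterexample with $\dim H$ maximal. Let $w$ be the
greatest $L_u$-subharmonic minorant of $\theta$, obtained as a regularized
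upper envelope. Put $\beta=\theta-w\ge0$, and define $\sigma$ by
\eqref{eq:sigma}.

\proofstep{1}{A lower bound for the gap}
We claim that, for some $\varepsilon>0$ and $C$,
\begin{equation}\label{eq:gap}
 \beta\ge\varepsilon\sigma-C\qquad\text{on }N.
\end{equation}
Otherwise there are $y_j$ with $\beta(y_j)\le j^{-2}\sigma(y_j)-j$. In
particular $\sigma(y_j)\to\infty$. Lemma~\ref{lem:selection} gives $x_j$
with $\sigma(x_j)\to\infty$, $w(x_j)>-\infty$, and
\[
 w-w(x_j)\le\theta-\theta(x_j)+j^{-1}\dist(\cdot,x_j).
\]
Take a limit $(N',H')$ along $x_j$. As explained in
Section~\ref{subsec:limits}, $X/u(x_j)$ converges to a half-plane
generator, and $w-w(x_j)$ converges to a subharmonic function for the
corresponding operator. By \eqref{eq:theta-limit}, this function is a
minorant of $\theta'$. But $\dim H'>\dim H$ by Lemma~\ref{lem:jump},
contrary to maximality.

\proofstep{2}{A larger minorant}
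Take $\ell$ from Proposition~\ref{prop:subsolution}. Then
$w+\ell\le\sigma$, so \eqref{eq:gap} gives
\[
 w+\varepsilon(w+\ell)-C\le w+\beta=\theta.
\]
The left side is $L_u$-subharmonic, and $w$ is the greatest such minorant.
Hence $w+\ell\le C/\varepsilon$.

Bounded geometry and \eqref{eq:harnack} provide a smooth exhaustion
$\chi\ge0$ with $|L_u\chi|$ bounded. For small $\delta>0$, the function
$w+\ell-\delta\chi$ attains its maximum and satisfies
$L_u(w+\ell-\delta\chi)\ge c/2$. This contradicts the maximum principle.
\end{proof}

\subsection{Rescaling with bounded multiplicity}

\begin{thm}\label{thm:nondivergence}
Let $\Om$ be uniformly squeezing, let $\Gamma<\Aut(\Om)$ be discrete, and
let $X\ne0$ be volume-contracting. There are points $x_j$ with
$\sup_j\theta(x_j)<\infty$ and constants $c_j\in\C$ such that $c_jX$
converges along $x_j$ to a nonzero complete field.
\end{thm}

\begin{proof}
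Put $u=\Rea h_X$. If $u\equiv0$, then $X$ is complete and we take a
constant sequence. So assume $u>0$, and suppose that the conclusion
fails. For the pair $(\Om,\Gamma)$ we have $\sigma=\theta$.
Lemma~\ref{lem:jump} therefore gives the following statement.
\begin{itemize}
\item[$(*)$] Whenever multiples of $X$ converge along a sequence to a
nonzero complete field, the limit group along that sequence is not
discrete.
\end{itemize}
The function $\psi=\log(\norm X/u)$ is Lipschitz by
Lemma~\ref{lem:fields}(ii) and \eqref{eq:harnack}. The quotient
$\phi=h_X/u$ is $L_u$-harmonic, and $0\le\log|\phi|\le\psi+C$. Define
\[
 \kappa=\sup\{\lambda\ge0:\theta-\lambda\psi
 \text{ is bounded below on }\Om\}\in[0,\infty].
\]
Since $\psi$ is bounded below, $\theta-\lambda\psi$ is bounded below for
every real $\lambda<\kappa$.

\proofstep{1}{The case $\kappa=\infty$}
Each function $\theta-j\log|\phi|$ is bounded below. Choose $x_j$ at which
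its value is within one of its infimum. With $\phi_j=\phi/\phi(x_j)$,
\begin{equation}\label{eq:phase}
 |\phi_j|\le\exp\frac{\theta-\theta(x_j)+1}j.
\end{equation}
The functions $w_j=j(\Rea\phi_j-1)$ are $L_u$-harmonic and vanish at
$x_j$. On each ball $B(x_j,R)$ they satisfy
$w_j\le\theta-\theta(x_j)+1+o(1)$. Take a limit $(N',H')$ along $x_j$,
with $u/u(x_j)\to u'$. By Harnack's inequality, $w_j$ converges locally
uniformly to an $L_{u'}$-harmonic function $w\le\theta'+1$.

In particular $\Rea\phi_j\to1$, and \eqref{eq:phase} gives $\phi_j\to1$.
Thus $h_X/h_X(x_j)\to u'$. By \eqref{eq:matsushima}, $X/h_X(x_j)$
converges to a half-plane generator $X'$ with $h_{X'}=u'$.
Theorem~\ref{thm:minorant}, applied with the minorant $w-1$, shows that
$H'$ is discrete. Since $iX'$ is complete, this contradicts $(*)$.

\proofstep{2}{A first limit when $\kappa<\infty$}
Choose constants $C_j$ with
\[
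 \beta_j=\theta-(\kappa-j^{-2})\psi+C_j\ge0.
\]
The function $\theta-(\kappa+j^{-2})\psi$ is not bounded below, and
$\theta\ge0$. So there are $y_j$ with $\psi(y_j)\to\infty$ and
$\beta_j(y_j)\le2j^{-2}\psi(y_j)$. Apply Lemma~\ref{lem:selection} with
$\psi$ in place of $\sigma$, and take a limit $(N',H')$ along the
resulting points $x_j$. We may assume that
\[
 X/\norm X(x_j)\longrightarrow Y\ne0,\qquad u/u(x_j)\longrightarrow u'.
\]
Since $\psi(x_j)\to\infty$, we have $\Rea h_Y=0$. Thus $Y$ is complete,
and $\dim H'\ge1$ by $(*)$. The inequality in Lemma~\ref{lem:selection}
passes to the limit as
\[
 \theta'\ge\kappa\log\bigl(\norm Y/u'\bigr)\qquad\text{on }N'.
\]
Let $U$ be the eigenfunction given by Lemma~\ref{lem:majorant}. The
quotient $u'/U$ is positive and $L_U$-harmonic, so minus its logarithm is
$L_U$-subharmonic. Since $U\le C\norm Y$, the function
\[
 w=\kappa\log(U/u')-C'
\]
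is an $L_U$-subharmonic minorant of $\theta'$ for large $C'$.

\proofstep{3}{A second limit}
Choose $Z=\pm iY$ so that the real function $h_Z$ is somewhere positive.
Then $\eta=h_Z/U$ is $L_U$-harmonic, and $M=\sup\eta$ lies in $(0,1]$.
Choose $x'_j\in N'$ at which the nonnegative function
\[
 (\theta'-w)+j(M-\eta)
\]
is within one of its infimum. That infimum is $o(j)$, by comparison with
fixed points where $\eta$ is close to $M$. Hence $\eta(x'_j)\to M$.
Harnack's inequality for $M-\eta$ gives $\eta\to M$ on each ball
$B(x'_j,R)$.

Take a limit $(N'',H'')$ along $x'_j$, with $U/U(x'_j)\to u''$. Then
$Z/(MU(x'_j))$ converges to a half-plane generator $X''$ with
$h_{X''}=u''$. The choice of $x'_j$ gives
\[
 (w+j\eta)-(w+j\eta)(x'_j)\le\theta'-\theta'(x'_j)+1.
\]
The left side is $L_U$-subharmonic and vanishes at $x'_j$. Its limit,
minus one, is an $L_{u''}$-subharmonic minorant of $\theta''$. By
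Theorem~\ref{thm:minorant}, $H''$ is discrete. However,
$\dim H''\ge\dim H'\ge1$ by Lemma~\ref{lem:jump}. This contradiction
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
Each $\Gamma$-orbit meets $B(x,1/2)$ in at most $Ce^{\theta(x)}$ points.
The image of this ball in the quotient thus has volume at least
$ce^{-\theta(x)}$. Since the total volume is finite, each sublevel set of
$\theta$ has bounded image in $\Gamma\backslash\Om$.

The points of Theorem~\ref{thm:nondivergence} can therefore be written as
$x_j=\gamma_j(z_j)$, with $z_j$ in a compact subset of $\Om$. The fields
$c_j\gamma_j^*X$ are locally bounded, and their norms $\norm\cdot$ at
$z_j$ are bounded below. The real parts of their divergences tend to zero.
A subsequence converges to a nonzero field, which is complete by
Lemma~\ref{lem:fields}(i).
\end{proof}

\section{Inward translations and the main theorem}\label{sec:main}

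We use the following splitting theorem. For compact quotients it is due
to Nadel \cite{Nad} and Frankel \cite{Fra95}.

\begin{thm}[{Kuai--Liu--Wu \cite[Theorem~2]{KLW}}]\label{thm:split}
A contractible uniformly squeezing bounded domain with a finite-volume
quotient is biholomorphic to $S\times W$, where $S$ is a bounded symmetric
domain, possibly a point, and $W$ is a contractible complex manifold with
discrete automorphism group.
\end{thm}

In this situation the K\"ahler--Einstein volume form is invariant under
$\Aut(S)$. It is therefore a product, and so is the metric. The factor $W$
has no flat de Rham factor, since its Ricci curvature is negative. It has
no symmetric one, since $\Aut(W)$ is discrete. Uniqueness of the de Rham
decomposition gives $\Aut(S\times W)=\Aut(S)\times\Aut(W)$.

For the rest of this section, let $\Om\Subset\C^n$ be uniformly squeezing,
with $\Gamma\backslash\Om$ of finite volume. A \emph{product presentation}
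is a biholomorphism $F:S\times W\to\Om$, with $S$ symmetric and
$\dim W>0$, under which each element of $\Gamma$ acts separately on the
two factors. We allow $S$ to be a point and $F=\id$. We write $\gamma y$
for the induced action on $W$, and $\pi:\Om\to W$ for the projection.

\subsection{Self-maps close to the identity}

\begin{prop}\label{prop:isolated}
If $\Aut(W)$ is discrete in a product presentation, then $\id_W$ is
isolated in $\mathcal O(W,W)$.
\end{prop}

\begin{proof}
We follow H.~Cartan's construction of a vector field from maps close to
the identity. Suppose $\Psi_j\to\id_W$ with $\Psi_j\ne\id_W$, and put
$G_j=F\circ(\id\times\Psi_j)\circ F^{-1}$. In this proof, norms and balls
are Euclidean. Fix a closed ball $B\subset\Om$, and let
$\varepsilon_j=\max_B|G_j-\id|>0$.

On the concentric half-ball, $|G_j^m-\id|\le m\varepsilon_j$ as long as
$m\varepsilon_j$ is less than its radius. By Vitali's theorem,
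$G_j^{m_j}\to\id$ on $\Om$ whenever $m_j\varepsilon_j\to0$. Hence for each
closed ball $B'\subset\Om$ there is $\tau>0$ such that
$\norm{dG_j^m-I}\le1/2$ on $B'$ when $m\varepsilon_j\le\tau$ and $j$ is
large. For $x$ in the concentric half of $B'$, sum the differences
$G_j^l(G_j(x))-G_j^l(x)$ over $0\le l<m$. This gives
\[
 |G_j^m(x)-x|\ge\tfrac m2\,|G_j(x)-x|.
\]
Take $m=\lfloor\tau/\varepsilon_j\rfloor$. Since $\Om$ is bounded, the
maps $(G_j-\id)/\varepsilon_j$ are locally bounded. A subsequence
converges to a holomorphic field $X$ with $\max_B|X|=1$.

Apply \eqref{eq:schwarz} to $G_j$ and divide by $\varepsilon_j$. In the
limit, $X$ is volume-contracting. It is induced by a field on $W$, and so
are the fields $c_j\gamma_j^*X$ of Theorem~\ref{thm:fields}. Their limit
is a nonzero complete field on $W$, which is impossible.
\end{proof}

\subsection{Translations at a peak point}

Fix a product presentation and $s_0\in S$. Put
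$f=F(s_0,\cdot):W\to\Om$. Let $p$ be a point of $\overline{f(W)}$ at
maximal Euclidean distance from the origin. By the maximum principle,
$p\notin f(W)$. Since $f(W)$ is closed in $\Om$, we have
$p\in\partial\Om$. The next lemma follows the use of peak functions in
\cite{KLW}.

\begin{lem}\label{lem:collapse}
There are $\gamma_j\in\Gamma$ such that $f(\gamma_jy)\to p$ locally
uniformly for $y\in W$.
\end{lem}

\begin{proof}
Use the Euclidean inner product to define
\[
 b(x)=|p|^2+\sup_{\gamma\in\Gamma}\Rea\ip{f(\gamma\pi(x))}p.
\]
This function is nonnegative, bounded, locally Lipschitz,
plurisubharmonic and $\Gamma$-invariant. Choose cutoffs $\chi_R$ on the
quotient, equal to one on a ball of radius $R$ about a fixed point, with
$|\nabla\chi_R|\le C/R$. Testing $\Delta b\ge0$ against $\chi_R^2b$ gives
\[
 \int_{\Gamma\backslash\Om}\chi_R^2|\nabla b|^2\,dV
 \le4\int_{\Gamma\backslash\Om}b^2|\nabla\chi_R|^2\,dV\longrightarrow0.
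\]
So $b$ equals its supremum $2|p|^2$. For a fixed $y_0$, choose $\gamma_j$
with $\Rea\ip{f(\gamma_jy_0)}p\to|p|^2$. By the maximum principle, every
limit of $f\circ\gamma_j$ is the constant $p$.
\end{proof}

\begin{prop}\label{prop:translations}
If $\partial\Om$ is continuous near $p$, then $\id_W$ is not isolated in
$\mathcal O(W,W)$.
\end{prop}

\begin{proof}
The local graph provides a vector $\nu$ and $t_0>0$ such that
$x+t\nu\in\Om$ for all $x\in\overline\Om$ near $p$ and $0<t\le t_0$. With
$\gamma_j$ as in Lemma~\ref{lem:collapse}, put
\[
 \Psi_{j,t}(y)=\gamma_j^{-1}\pi\bigl(f(\gamma_jy)+t\nu\bigr)
 \qquad(0\le t\le t_0).
\]
These maps are eventually defined on each compact subset of $W$, and
$\Psi_{j,0}=\id$.

Fix a closed metric ball $B\subset W$ with center $y_0$. The points
$\pi(f(\gamma_jy_0)+t_0\nu)$ converge to $\pi(p+t_0\nu)\in W$, whereas
$\gamma_jy_0$ leaves every compact set. Since $\Gamma$ acts on $W$ by
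isometries of a complete metric, $\dist(\Psi_{j,t_0}(y_0),y_0)\to\infty$.
Given $\varepsilon>0$, continuity in $t$ therefore gives $t_j$ with
\[
 \max_{y\in B}\dist(\Psi_{j,t_j}(y),y)=\varepsilon
\]
for all large $j$. The metric of $W$ is equivalent to its Kobayashi
metric, so the maps $\Psi_{j,t_j}$ are locally uniformly Lipschitz. A
subsequence converges to a holomorphic map $\Psi^\varepsilon:W\to W$ whose
maximal displacement on $B$ is $\varepsilon$. By normality and the
identity theorem, $\Psi^\varepsilon\to\id_W$ as $\varepsilon\downarrow0$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Harish-Chandra realization of a bounded symmetric domain is convex, so
(i) implies (ii) and (iii). Dilation toward the center shows that (iii)
implies (iv).

\proofstep{1}{(ii) implies (i)}
The hypotheses are biholomorphically invariant, so we may assume that
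$\Om$ has continuous boundary. Apply Lemma~\ref{lem:collapse} with $S$ a
point. It gives automorphisms converging to a constant $p\in\partial\Om$.
A small cylinder about $p$ meets $\Om$ in a contractible set. Every compact
subset of $\Om$ is carried into that set by an automorphism. Hence all
homotopy groups of $\Om$ vanish, and $\Om$ is contractible.

By Theorem~\ref{thm:split}, $\Om$ is biholomorphic to $S\times W$ with
$\Aut(W)$ discrete. If $\dim W>0$, this is a product presentation.
Propositions~\ref{prop:isolated} and~\ref{prop:translations} then
contradict each other. So $W$ is a point.

\proofstep{2}{(iv) implies (i)}
The domain is contractible, and Theorem~\ref{thm:split} applies again.
Suppose $\dim W>0$, and let $G_t$ be the given path. Then
$\pi\circ G_t\circ f$ is a path in $\mathcal O(W,W)$ from $\id_W$ to a
constant map. This contradicts Proposition~\ref{prop:isolated}.
\end{proof}

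\section{Applications and examples}\label{sec:applications}

\subsection{Domains with discrete automorphism group}

For these domains neither contractibility nor the splitting theorem is
needed, and a single boundary point suffices.

\begin{cor}\label{cor:discrete}
Let $\Om\Subset\C^n$ be a uniformly squeezing domain with a finite-volume
quotient and discrete automorphism group. Then the identity is isolated in
$\mathcal O(\Om,\Om)$. In particular, $\Om$ has no nontrivial continuous
semigroup of holomorphic self-maps. If a Euclidean ball contains $\Om$ and
its boundary sphere meets $\partial\Om$ at $p$, then $\partial\Om$ is not
continuous near $p$.
\end{cor}

\begin{proof}
Apply Propositions~\ref{prop:isolated} and~\ref{prop:translations} with
$S$ a point, placing the origin at the center of the ball.
\end{proof}

Teichm\"uller spaces of finite dimension at least two satisfy these
hypotheses; see \cite[Section~1]{KLW} for references. Other examples come
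from smooth algebraic families of hyperbolic curves of finite type over a
hyperbolic curve of finite type. The universal cover of the total space is
a two-dimensional \emph{Bers--Griffiths domain} in the sense of
\cite{KLW}.

\begin{cor}
A two-dimensional Bers--Griffiths domain that is biholomorphic to a
starlike domain, or to a bounded domain with continuous boundary, is
biholomorphic to the bidisc.
\end{cor}

\begin{proof}
Such domains are uniformly squeezing and have finite-volume quotients.
Apart from the bidisc, they have discrete automorphism groups
\cite[Theorem~3 and the following paragraph]{KLW}. Apply
Theorem~\ref{thm:main}.
\end{proof}

\subsection{The role of the hypotheses}

Bers--Griffiths domains show that uniform squeezing, finite volume and
topological contractibility together do not imply symmetry. The convex
domain $\{|z_1|^2+|z_2|^4<1\}$ is uniformly squeezing and has noncompact
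automorphism group, but it is not symmetric. Thus finite volume cannot be
replaced by noncompactness of the group.

The constants in Theorem~\ref{thm:fields} cannot be required to be real.
For $X=-z\partial_z$ on the disc, $h_X=(1+|z|^2)/(1-|z|^2)$ is real. Every
limit of real multiples of pullbacks of $X$ has real divergence, so it is
complete only if it is zero. The automorphisms arise at imaginary times of
the limit semigroup, as they do in \cite{Qin}.

\end{document}
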